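\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bn}{\mathbf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bc}{\mathbf c}
\newcommand{\bP}{\mathbf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\app}{{\rm app}}

\begin{document}

\title{Incompressible fluid problems on freely moving surfaces: Wrinkled solutions and non-uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

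\begin{abstract}
The Navier--Stokes equations for a closed, viscous, inextensible surface of unknown shape are studied in the class of weak solutions that satisfy the energy inequality. The surface is unforced or loaded by a constant pressure difference. We show that, for every viscosity, the initial value problem is ill-posed in this class. Arbitrarily close to any smooth initial data there are data with a continuum of solutions. Moreover, every smooth solution with positive definite stress is, on its whole time interval, a $C^1$ limit of such non-unique solutions. The solutions are $C^1$ embedded surfaces with continuous velocity and H\"older continuous pressure and rate of strain. They are obtained from a Nash--Kuiper theorem for the surface Navier--Stokes system, in which the corrugations travel as waves and are steered by small shear stresses. We also prove that a smooth solution with positive definite stress is unique in the same class.
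\end{abstract}

\section{Introduction}
Liquid films and lipid membranes are often modeled as two-dimensional fluids that carry their domain with them. For a closed inextensible surface $\Gamma(t)\subset\R^3$ of unit density and viscosity $\mu>0$, the velocity $\bu$ and the surface pressure $\pi$ satisfy
\begin{equation}\label{NS}
\dot\bu=\Div_\Gamma\big(-\pi\bP+2\mu E_s(\bu)\big)+p\,\bn,\qquad \Div_\Gamma\bu=0,\qquad V_\Gamma=\bu\cdot\bn .
\end{equation}
Here $\bn$ is the unit normal, $\bP$ the tangential projector, $E_s(\bu)$ the surface rate-of-strain tensor and $V_\Gamma$ the normal velocity of $\Gamma(t)$. The area force comes from a constant pressure difference $p\in\R$, and $p=0$ is allowed. The system was derived by Jankuhn, Olshanskii and Reusken \cite{JOR} and by Koba, Liu and Giga \cite{KLG}; see also \cite{HZE,AD,BRS}. In \cite{JOR} the Stokes problem on a stationary surface is shown to be well-posed, and the well-posedness of the full system is left open.

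Most of the later analysis concerns surfaces that are stationary \cite{PSW} or move in a prescribed way \cite{ORZ}. In that setting the surface Korn inequality of \cite{JOR} turns the viscous dissipation into an $H^1$ bound, and weak solutions are unique, as they are in the plane. For a surface of unknown shape, local strong solutions have been constructed in the presence of bending forces by Wang, Zhang and Zhang \cite{WZZ} and recently by Abels, Liu and Poiatti \cite{ALP}. We know of no result on weak solutions of \eqref{NS}. The basic question is whether the energy inequality determines the motion, as it does for a two-dimensional viscous fluid in a given domain.

Our main result is that it does not. We work with weak solutions whose flow map is Lipschitz, whose pressure and rate of strain are bounded, and which satisfy the energy inequality. We call them Leray--Hopf solutions. Theorem~\ref{ThmData} shows that all smooth initial data are limits, in $C^1$ for the surface and in $C^0$ for the velocity, of data with a continuum of Leray--Hopf solutions on some time interval. This holds for every genus, every viscosity and without forcing. Theorem~\ref{ThmMain} shows that near a smooth solution with positive definite stress the same happens on the whole interval of existence. An inflated round sphere at rest is an example. The solutions consist of $C^1$ embedded surfaces, their stress is positive definite and H\"older continuous, and they agree up to a prescribed time before their shapes separate. Both theorems follow from an analogue of the Nash--Kuiper theorem for \eqref{NS}, Theorem~\ref{ThmNK}.

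The second result shows that the solution concept is not too weak. By Theorem~\ref{ThmWS}, a smooth solution with positive definite stress is the only Leray--Hopf solution with its data, and it is stable in the energy norm. Uniqueness thus holds at every such solution and fails in each of its neighborhoods.

The iteration that we use is the one of Nash \cite{Nash} and Kuiper \cite{Kuiper}, in the form given in \cite{CDS}. The use of subsolutions, and the density of data with many admissible solutions, go back to work on the Euler equations \cite{DS,SW}. For the Navier--Stokes equations in flat space, convex integration gives solutions outside the Leray--Hopf class \cite{BV}. Non-uniqueness within that class has been obtained in three dimensions by other means \cite{ABC,HWY,HQSZ}. Wrinkled isometric embeddings were related to planar continuum mechanics in \cite{ACLSW}, and convex integration was applied to elastodynamics in \cite{MQ}.

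The difficulty specific to \eqref{NS} is that the corrugations have to obey the momentum balance. Under tension they must travel along characteristics, and their amplitude is then fixed by a transport equation. A stress exerts only tangential forces at leading order, so it cannot create a corrugation directly. We first send a weak auxiliary wave across the surface, which makes the tangent plane turn quickly along the characteristics. A small shear stress then steers the amplitude along any prescribed path. This shear stress is admissible because the fluid is viscous: it only changes the metric slightly. The argument combines geometric optics \cite{Lax} with ideas from oscillatory control \cite{SL} and from the algebraic solution of underdetermined linear systems \cite[\S2.3.8]{Gromov}. That wave equations with H\"older coefficients can lose uniqueness is known from \cite{CJS}.

Section~\ref{s_prelim} gives the Lagrangian form of the equations. Weak solutions are defined in Section~\ref{s_weak}, where weak--strong uniqueness is proved. Section~\ref{s_waves} constructs the traveling corrugations and Section~\ref{s_NK} iterates them. The non-uniqueness theorems are proved in Section~\ref{s_non}. Two remainder estimates are deferred to the Appendix.

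\section{Preliminaries}\label{s_prelim}
Let $M$ be a smooth, closed, connected, oriented surface with an area form $dA$. We use only charts in which $dA=dx^1\wedge dx^2$, and norms refer to a fixed auxiliary metric. We write $z=(t,x)$. The differential in $x$ is denoted by $d$ and the differential in $z$ by $\partial$. For $Y,Z:M\to\R^3$, $dY\cdot dZ$ is the symmetric part of the tensor $\partial_kY\cdot\partial_lZ$, and a colon denotes contraction. Put
\[
N(X)=\partial_1X\times\partial_2X,\qquad V(X)=\frac13\int_MX\cdot N(X)\,dA .
\]
The volume $V$ comes from a symmetric trilinear form, and its first variation is $Z\mapsto\int_MN(X)\cdot Z\,dA$.

Let $X(t,\cdot):M\to\Gamma(t)$ be the flow map of a smooth solution of \eqref{NS}, with $dA$ the initial area form, and let $g$ be the induced metric. Then $X_t=\bu\circ X$, and $g_t$ is the pull-back of $2E_s(\bu)$. Let $\sigma=(\sigma^{kl})$ be the stress in material coordinates and put $\Div(\sigma\nabla X)=\partial_k(\sigma^{kl}\partial_lX)$. The system \eqref{NS} becomes
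\begin{align}
X_{tt}&=\Div(\sigma\nabla X)+pN(X),\label{mom}\\
\sigma&=-\pi\gamma-\mu\gamma_t,\qquad \gamma=g^{-1},\qquad\det g=1,\label{con}\\
g&=dX\cdot dX.\label{iso}
\end{align}
Since $g:\gamma_t=0$, \eqref{con} gives $\pi=-\frac12\sigma:g$ and
\begin{equation}\label{ode}
\mu\gamma_t=-\sigma+\tfrac12(\sigma:g)\gamma .
\end{equation}
Conversely, the ordinary differential equation \eqref{ode} preserves $\det g$. Hence $\sigma$ and an initial metric with determinant one determine $g$ and $\pi$ through \eqref{con}.

If $\sigma$ is smooth and positive definite, \eqref{mom} is a semilinear system of wave equations. We use the standard fact that a smooth solution on a compact time interval persists under small smooth perturbations of $\sigma$ and of the Cauchy data, and depends smoothly on them. We write $\Box=\partial_t^2-\Div(\sigma\nabla\,\cdot\,)$ and denote the linearization of \eqref{mom} at $X$ by
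\[
\cL Y=\Box Y-p(\partial_1Y\times\partial_2X+\partial_1X\times\partial_2Y).
\]

We shall consider triples $(X,\sigma,g)$ that satisfy \eqref{mom} and \eqref{con} but not necessarily \eqref{iso}. Their \emph{defect} and \emph{energy} are $D=g-dX\cdot dX$ and
\begin{equation}\label{energy}
\cE(t)=\frac12\int_M\big(|X_t|^2+\sigma:D\big)\,dA-pV(X)+\frac12\int_0^t\!\!\int_M\sigma:g_t\,dA\,dt'.
\end{equation}
Note that $\frac12\sigma:g_t=\frac\mu2|g_t|_g^2$. If $D=0$, this equals $2\mu|E_s(\bu)|^2$, and $\cE$ is the sum of the kinetic, potential and dissipated energy. For a smooth triple, multiplication of \eqref{mom} by $X_t$ gives
\begin{equation}\label{dE}
\cE'(t)=\int_M\big(\sigma:D_t+\tfrac12\sigma_t:D\big)\,dA .
\end{equation}

We also need a right inverse of the surface divergence on vector fields that may have a normal component; compare \cite{Bus}.

\begin{lem}\label{LemDiv}
Let $X$ be a smooth immersion with induced metric $g$, $\det g=1$, and let $\kappa=\Div_\Gamma\bn$. Put $\cR f=\Div(\Psi\gamma\nabla X)$, where $(\Delta_g-\kappa^2)\Psi=f$. Then $\cR:H^k\to H^{k+1}$ is bounded for all $k\ge-1$, depends smoothly on $X$, and $\gamma:(dX\cdot d\cR f)=f$.
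\end{lem}
\begin{proof}
A closed surface is not minimal, so $\Delta_g-\kappa^2$ is invertible. We have $\cR f=\nabla_\Gamma\Psi-\Psi\kappa\bn$, and the surface divergence of this field is $\Delta_g\Psi-\kappa^2\Psi$.
\end{proof}

\section{Weak solutions and weak--strong uniqueness}\label{s_weak}
The dissipation controls $E_s(\bu)$, but not the derivatives of the normal velocity. The following definition therefore asks for regularity of $g_t$ only.

\begin{defi}\label{DefWeak}
A \emph{weak solution} of \eqref{NS} on $[0,T]$ is a Lipschitz map $X:[0,T]\times M\to\R^3$ together with $\pi\in L^\infty$ such that:
\begin{enumerate}[(i)]
\item the map $t\mapsto g(t):=dX(t)\cdot dX(t)$ is Lipschitz from $[0,T]$ to $L^\infty(M)$, and $\det g=1$;
\item \eqref{mom} holds in the sense of distributions, with $\sigma$ given by \eqref{con}.
\end{enumerate}
Then $X_t$ is weakly continuous in $L^2(M)$, and the \emph{initial data} are $(X,X_t)|_{t=0}$. We speak of a \emph{Leray--Hopf solution} if $\cE(t)\le\cE(0)$ for all $t$.
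\end{defi}

\begin{rem}
Suppose that $X\in C^1$ and that each $X(t)$ is an embedding. Testing \eqref{mom} with $\mathbf v(t,X)$, where $\mathbf v$ is a smooth field on $\R\times\R^3$, gives the usual Eulerian weak form
\[
\frac d{dt}\int_{\Gamma(t)}\bu\cdot\mathbf v=\int_{\Gamma(t)}\big(\bu\cdot\dot{\mathbf v}+\pi\Div_\Gamma\mathbf v-2\mu E_s(\bu):E_s(\mathbf v)+p\,\bn\cdot\mathbf v\big).
\]
Here $E_s(\bu)$ is the push-forward of $\frac12g_t$. It measures the rate at which material curves change length, and $\frac12g_t$ is the distributional limit of the classical rates of strain of any smooth motions converging to $X$ in $C^1$.
\end{rem}

The next proof uses the relative energy method \cite{Daf}; see \cite{FH} for a free boundary problem. The pressure does not drop out of the relative energy inequality, and we remove it with Lemma~\ref{LemDiv}.

\begin{thm}\label{ThmWS}
Let $(\bar X,\bar\pi)$ be a smooth solution on $[0,T]$ with positive definite stress $\bar\sigma$, and let $(X,\pi)$ be a Leray--Hopf solution. Then $Z=X-\bar X$ satisfies
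\[
\|Z_t(t)\|_{L^2}+\|Z(t)\|_{H^1}\le C\big(\|Z_t(0)\|_{L^2}+\|Z(0)\|_{H^1}\big),\qquad 0\le t\le T,
\]
where $C$ depends on the smooth solution and on $\|dX\|_{L^\infty}$ and $\|\pi\|_{L^\infty}$. In particular, $X=\bar X$ if the initial data agree.
\end{thm}
\begin{proof}
Write $v=X_t$ and $\delta f=f-\bar f$. Let $\|\cdot\|$ be the norm of $L^2(M)$, let $\iint$ denote integration over $(0,t)\times M$, and put
\[
H=\tfrac12\|Z_t\|^2+\tfrac12\int_M\bar\sigma:(dZ\cdot dZ).
\]
Test \eqref{mom} with $\bar v$ and use the equation for $\bar v_t$. After an integration by parts in time we get
\begin{multline*}
\Big[\int_Mv\cdot\bar v+\bar\sigma:(dX\cdot d\bar X)\Big]_0^t\\
=\iint\bar\sigma_t:(dX\cdot d\bar X)-\delta\sigma:(dX\cdot d\bar v)+p\big(N(X)\cdot\bar v+N(\bar X)\cdot v\big).
\end{multline*}
Subtract this from the sum of the two energy relations, and use $dZ\cdot dZ=g+\bar g-2\,dX\cdot d\bar X$. The result is
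\begin{equation}\label{rel}
[H]_0^t\le p[V_2]_0^t+\iint\tfrac12\bar\sigma_t:(dZ\cdot dZ)-pN(Z)\cdot\bar v-\tfrac12\delta\sigma:\delta g_t+\delta\sigma:(dZ\cdot d\bar v),
\end{equation}
where $V_2=V(X)-V(\bar X)-\int_MN(\bar X)\cdot Z=O(\|Z\|\,\|dZ\|)$.

The metric $g$ is bounded and has determinant one, so $\gamma$ is bounded and uniformly positive. We have
\[
\delta\sigma=-\delta\pi\,\bar\gamma+\tau,\qquad \tau=-\pi\,\delta\gamma-\mu\,\delta\gamma_t=\mu\gamma\,\delta g_t\,\gamma+O(|dZ|).
\]
From $\gamma:g_t=\bar\gamma:\bar g_t=0$ we get $\bar\gamma:\delta g_t=-\delta\gamma:(\bar g_t+\delta g_t)$. Also $\delta\gamma=-2\bar\gamma(d\bar X\cdot dZ)\bar\gamma+O(|dZ|^2)$. Hence the last two terms of the integrand in \eqref{rel} equal
\[
-\tfrac\mu2|\delta g_t|_g^2+\delta\pi\,B(dZ)+O\big(|dZ|\,|\delta g_t|+|dZ|^2\big),
\]
where $B(dZ)=\big(\bar\gamma(d\bar X\cdot dZ)\bar\gamma\big):\bar g_t-\bar\gamma:(dZ\cdot d\bar v)$ is linear in $dZ$ with smooth coefficients.

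Let $\Phi=\cR B(dZ)$, with $\cR$ taken for $\bar X(t)$. By Lemma~\ref{LemDiv} with $k=0$ and $k=-1$,
\[
\|\Phi\|_{H^1}\le C\|dZ\|,\qquad\|\Phi\|\le C\|Z\|,\qquad\|\Phi_t\|\le C(\|Z_t\|+\|Z\|).
\]
Testing the difference of the two momentum equations with $\Phi$ gives
\[
\iint\delta\pi\,B(dZ)=\Big[\int_MZ_t\cdot\Phi\Big]_0^t+\iint\sigma:(dZ\cdot d\Phi)+\tau:(d\bar X\cdot d\Phi)-Z_t\cdot\Phi_t-p\,\delta N\cdot\Phi .
\]
We use $|\sigma|\le C(1+|\delta g_t|)$ and the boundedness of $dZ$. The last integral is then at most $C\int_0^t(H+\|Z\|^2+\|\delta g_t\|H^{1/2})$. We insert this in \eqref{rel} and absorb the terms with $\delta g_t$, and obtain
\[
H(t)\le C\big(H(0)+\|Z(0)\|^2+\|Z(t)\|^2\big)+C\int_0^t(H+\|Z\|^2).
\]
Since $\|Z(t)\|^2\le2\|Z(0)\|^2+C\int_0^tH$, Gronwall's lemma completes the proof.
\end{proof}

\section{Traveling corrugations}\label{s_waves}
\begin{defi}
A \emph{subsolution} on $[0,T]$ is a smooth triple $(X,\sigma,g)$ that satisfies \eqref{mom} and \eqref{con}, such that each $X(t)$ is an embedding and both $\sigma$ and $D$ are positive definite.
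\end{defi}

In this section and the next we fix a subsolution $(\bar X,\bar\sigma,\bar g)$ with defect $\bar D$, a time $t_*\in(0,T)$ and an exponent $\beta\in(0,1)$. We extend $\bar\sigma$ smoothly and solve \eqref{mom} and \eqref{ode}. This continues the subsolution to a compact interval $I$ with $[0,T]$ in its interior.

\subsection{Phases and states}\label{s_states}
Fix a finite atlas and a number $c_*$ larger than $\sup|\bar\sigma|^{1/2}$ in each chart. For small $r>0$, cover $M$ by coordinate discs $B(x_0,r)$ whose centers are separated by a fixed multiple of $r$. Let $a$ range over those points of $t_*+r\mathbb Z$ for which $(a+r,a+3r)$ meets $[0,T]$. To each pair $(a,x_0)$ we attach a \emph{cone} $\Omega$, a \emph{core} $K$ and two \emph{windows} $J^\pm$:
\begin{gather*}
\Omega=\{a\le t\le a+4r,\ |x-x_0|\le(2+12c_*)r-c_*(t-a)\},\\
K=[a+r,a+3r]\times\bar B(x_0,r),\\
J^-=[a+\tfrac14r,a+\tfrac12r],\qquad J^+=[a+\tfrac72r,a+\tfrac{15}4r].
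\end{gather*}
No window contains $t_*$. The interiors of the cores cover $[0,T]\times M$, with a multiplicity bounded in terms of $M$ alone. The number of cones that meet a given cone is bounded independently of $r$.

At the center of each cone choose three covectors that have unit length and directions $\alpha$, $\alpha+60^\circ$, $\alpha+120^\circ$ with respect to $\bar D$. The sum of their tensor squares is $\frac32\bar D$. We choose the angles $\alpha$ one cone at a time. By the bound on the overlap, we can arrange that lines belonging to intersecting cones are separated by an angle independent of $r$. For each of the covectors, solve $\varphi_t=\bar\sigma(d\varphi,d\varphi)^{1/2}$ on $\Omega$, with the corresponding linear function as data at $t=a$. For small $r$ the solution is smooth, and $d\varphi$ differs from the covector by $O(r)$.

We fix such an $r$ and obtain finitely many \emph{phases} $\varphi_j$, with sets $\Omega_j$, $K_j$, $J_j^\pm$. The three phases of a cone are called \emph{siblings}. With $\xi_j=d\varphi_j$, the covectors $\xi_i$ and $\xi_j$ are independent on $\Omega_i\cap\Omega_j$ for $i\ne j$. Moreover,
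\begin{equation}\label{cone}
\text{on each core, }\bar D=\textstyle\sum_j\rho_j\,\xi_j\otimes\xi_j\ \text{ with }\rho_j>0,
\end{equation}
where the sum is over the three siblings.

Given $X$, $\sigma$ and a phase $\varphi$, with $\xi=d\varphi$, we define
\begin{gather*}
\eta=\xi_1\partial_2-\xi_2\partial_1,\qquad e=dX(\eta),\qquad L=\partial_t-\varphi_t^{-1}\sigma^{kl}\xi_k\partial_l,\\
\cD=L+\frac p{2\varphi_t}\,e\times,\qquad\cT=\cD+\frac{\Box\varphi}{2\varphi_t}.
\end{gather*}
In the definition of $\eta$ the subscripts denote components, and $\xi(\eta)=0$. The vector $e\in\R^3$ points along the wave crests. Elsewhere a subscript $i$ or $j$ indicates the phase.

The integral curves of $L$ are the \emph{rays}. Suppose that their speed is less than $c_*$. Then each backward ray from a point of $\Omega$ stays in $\Omega$ down to $t=a$. A ray that starts at $t=a$ in $B^0=\bar B(x_0,(1+4c_*)r)$ stays away from the lateral boundary of $\Omega$. A ray that meets $K$ starts in $B(x_0,(1+3c_*)r)$.

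\begin{defi}
A \emph{state} is a smooth solution $(X,\sigma,g)$ of \eqref{mom}, \eqref{con} on $I\times M$, together with phases $\varphi_j\in C^\infty(\Omega_j)$, such that:
\begin{enumerate}[(S1)]
\item $\sigma$ is positive definite, $|\sigma|^{1/2}<c_*$ in each chart, and $\partial_t\varphi_j=\sigma(\xi_j,\xi_j)^{1/2}>0$;
\item $\xi_i$ and $\xi_j$ are independent on $\Omega_i\cap\Omega_j$ for $i\ne j$;
\item along a ray of $\varphi_j$ that starts in $B_j^0$, no nonzero solution of $\cD_jy=0$ is orthogonal to $e_j$ throughout $J_j^-$ or throughout $J_j^+$;
\item all these objects depend smoothly on a parameter $s\in[0,1]$, and they are independent of $s$ for $t\le t_*$.
\end{enumerate}
\end{defi}

The parameter $s$ is suppressed in the notation, and all estimates are uniform in $s$. By (S1), (S2) and the Cauchy--Schwarz inequality,
\begin{equation}\label{trans}
L_i\varphi_j>0\quad\text{and}\quad\xi_j(\eta_i)\ne0\qquad\text{on }\Omega_i\cap\Omega_j,\ i\ne j .
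\end{equation}
We measure the distance between two states by
\begin{multline*}
\|\hat X-X\|_{C^0}+\|(\hat\sigma,\hat g,\hat g_t)-(\sigma,g,g_t)\|_{C^\beta}\\
+\|\hat\cE-\cE\|_{C^1(I)}+\sum_j\|\hat\varphi_j-\varphi_j\|_{C^1(\Omega_j)} .
\end{multline*}

\begin{lem}\label{LemStart}
There are states arbitrarily close in $C^\infty$ to the given subsolution and phases such that, for some $t_1\in(t_*,T]$, the integral $\int_M|X(t_1)|^2dA$ takes different values at $s=0$ and $s=1$.
\end{lem}
\begin{proof}
We first achieve (S3), keeping $\bar\sigma$, $\bar g$ and the phases fixed. Let $P_1,\dots,P_n$ be smooth solutions of $\cL P=0$. For small $w\in\R^n$, let $X^w$ solve \eqref{mom} with the Cauchy data of $\bar X+\sum w_lP_l$ at the left end of $I$. Fix a phase $\varphi$ and a window, with midpoint $t_0$. If $\cD y=0$, then $L(y\cdot Y)=y\cdot\cD Y$ for every $Y$. So (S3) holds for this window if the map
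\[
F(w,x,y)=\big(y\cdot\cD^ke(t_0,x)\big)_{k=0,\dots,4}\in\R^5,\qquad(t_0,x)\in\Omega,\quad|y|=1,
\]
computed for $X^w$, has no zero for the chosen $w$.

Fix $z_0=(t_0,x)$ and $y$, and let $\psi$ be a sibling of $\varphi$. Let $P^k$ solve $\cL P^k=0$, with Cauchy data at $t_0$ that agree near $x$ with those of the polynomial $\big(\partial\psi(z_0)(z-z_0)\big)^{k+1}y$. The covector $\partial\psi(z_0)$ is characteristic, so $\cL$ maps this polynomial to $O(|z-z_0|^k)$. Hence $P^k$ differs from it by $O(|z-z_0|^{k+2})$. The variation of $y\cdot\cD^le(z_0)$ in the direction $P^k$ is therefore zero for $l<k$. For $l=k$ it equals $(k+1)!\,(L\psi)^kd\psi(\eta)$, which is nonzero by \eqref{trans}. Thus $P^0,\dots,P^4$ make $\partial_wF$ surjective at $(0,x,y)$.

By compactness, one finite list $P_1,\dots,P_n$ makes $\partial_wF$ surjective for all small $w$, all $(x,y)$ and all phases and windows. Since $(x,y)$ has four dimensions, each zero set $F^{-1}(0)$ has dimension $n-1$. Almost every small $w$ lies outside their projections. We fix such a $w$ and write $X$ for $X^w$.

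Next let $\rho(t)$ be smooth, zero for $t\le t_*$ and strictly increasing for $t>t_*$. Replace $\bar\sigma$ by $\bar\sigma+\zeta\rho\bar\gamma$. The metric $\bar g$ still solves \eqref{ode}. Solve \eqref{mom} and the equations for the phases with unchanged initial data. For small $\zeta$, (S1)--(S3) persist. The function $\mathcal I(t)=\int_M|X|^2$ satisfies
\[
\mathcal I''=2\int_M|X_t|^2-\sigma:(dX\cdot dX)+pX\cdot N(X).
\]
By the energy estimate for $\cL$, the derivative $\partial_\zeta X$ at $\zeta=0$ is $O\big((t-t_*)\rho(t)\big)$ in $C^1$ for $t\ge t_*$. Hence
\[
\partial_\zeta\mathcal I''=-2\rho\int_M\bar\gamma:(dX\cdot dX)+O\big((t-t_*)\rho\big)
\]
is negative on some interval $(t_*,t_1]$, and so $\partial_\zeta\mathcal I(t_1)<0$. Take $\zeta=s\zeta_0$ with $\zeta_0>0$ small.
\end{proof}

\subsection{Adding a wave}
Fix a state and a phase $\varphi=\varphi_j$. Let $\cC_j$ be the space of smooth scalar or vector functions of $(z,\theta)\in\Omega_j\times\R/2\pi\mathbb Z$ that have mean zero in $\theta$ and satisfy two support conditions. They vanish for $t<\min J^-$ and for $t>\max J^+$, and they vanish outside the rays that start in some compact subset of the interior of $B^0$. Such functions are extended by zero to $I\times M$. We require them to depend on $s$ as in (S4).

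\begin{lem}\label{LemControl}
For each $G\in\cC_j$ there are a vector $W\in\cC_j$ and a scalar $b\in\cC_j$ with $\cT W-be=G$ and $b$ supported in $J^+$. If $G$ is supported in one of the two windows, then $W$ and $b$ can instead both be taken with support in that window.
\end{lem}
\begin{proof}
Along each ray let $U$ be the matrix solution of $\cT U=0$ with $U=\mathrm{Id}$ at $t=a$. It is a positive multiple of an orthogonal matrix whose columns solve $\cD y=0$. Let $J$ be the window to be used, and let $\chi(t)$ be smooth, positive inside $J$ and zero outside. Put $f=U^{-1}e$. By (S3), the matrix $S=\int\chi ff^Tdt$ is invertible. Set
\[
b=-\chi\,f\cdot S^{-1}\!\int U^{-1}G\,dt,\qquad W=U\int_a^t(U^{-1}G+bf)\,dt',
\]
with all integrals taken along the ray. Then $\cT W-be=G$, and $W$ vanishes after $J$. Since $t_*\notin J$, the values of $W$ and $b$ for $t\le t_*$ depend only on the state and on $G$ for $t\le t_*$.
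\end{proof}

We shall perturb the stress by multiples of the shear
\[
\Sigma=\frac2{\varphi_t}\big(\eta\otimes\sigma\xi+\sigma\xi\otimes\eta\big),\qquad\text{for which}\qquad\Sigma\xi=2\varphi_t\,\eta,\quad\Sigma(\xi,\xi)=0 .
\]

\begin{lem}\label{LemWave}
Let $W_1,b_1\in\cC_j$ satisfy $\cT W_1=b_1e$, and let $m\ge2$. There are an integer $Q$, smooth maps $Y_k$ on $I\times M$ and $W_k,b_k\in\cC_j$, with $b_k$ supported in $J^+$ for $k\ge2$, such that for all large $\lambda$ there is a state with
\begin{align}
X^\lambda&=X+\sum_{k=1}^Q\lambda^{-k}\big(W_k(z,\lambda\varphi)+Y_k(z)\big)+O_{C^m}(\lambda^{-m}),\label{expX}\\
\sigma^\lambda&=\sigma+\sum_{k=1}^Q\lambda^{-k}b_k(z,\lambda\varphi)\,\Sigma,\qquad\varphi_j^\lambda=\varphi_j .\label{expS}
\end{align}
Its distance from the given state tends to zero as $\lambda\to\infty$. On compact sets disjoint from the supports of the $b_k$, we have $\varphi_i^\lambda-\varphi_i=O(\lambda^{-1})$ in $C^m$ for all $i$.
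\end{lem}
\begin{proof}
\emph{The momentum equation.} Insert the sums in \eqref{expX} and \eqref{expS} into \eqref{mom}, and treat $\theta=\lambda\varphi$ as an independent variable. We have $\varphi_t^2=\sigma(\xi,\xi)$ and $\Sigma(\xi,\xi)=0$. Adding $W_\theta\otimes\xi$ to $dX$ changes $N(X)$ by exactly $W_\theta\times e$. Hence no positive power of $\lambda$ appears. The coefficient of $\lambda^0$ is $2\varphi_t\partial_\theta(\cT W_1-b_1e)=0$. For $k\ge2$ the coefficient of $\lambda^{1-k}$ is
\[
2\varphi_t\,\partial_\theta(\cT W_k-b_ke)+\cL Y_{k-1}-\big(2\varphi_t\,\partial_\theta b_1+p\,\partial_\theta W_1\times\big)dY_{k-1}(\eta)+F_k,
\]
where $F_k$ depends only on $W_n,b_n$ for $n<k$ and on $Y_n$ for $n<k-1$.

The mean of this coefficient in $\theta$ is $\cL Y_{k-1}+\langle F_k\rangle$. We make it zero by solving for $Y_{k-1}$, with zero data at the left end of $I$. Each term of $F_k$ that depends on $\theta$ contains a factor $W_n$ or $b_n$, or a derivative of one. Thus what remains has the form $2\varphi_t\partial_\theta(\cT W_k-b_ke-G_k)$ with a known $G_k\in\cC_j$. Lemma~\ref{LemControl} gives $W_k$ and $b_k$. We stop at $k=Q$ and put $Y_Q=0$. This yields an approximate solution $X^\app$ with residual $O(\lambda^{-Q})$.

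Let $X^\lambda$ solve \eqref{mom} with the stress \eqref{expS} and with the Cauchy data of $X$ at the left end of $I$. The first derivatives of $\sigma^\lambda$ are bounded uniformly in $\lambda$. It is shown in the Appendix that $X^\lambda$ therefore exists on $I$ and satisfies \eqref{expX} if $Q$ is large.

\emph{The metric.} We have $\sigma^\lambda-\sigma=O(\lambda^{\beta-1})$ in $C^\beta$. Let $g^\lambda$ solve \eqref{ode} with unchanged data at the left end of $I$. By continuous dependence for ordinary differential equations in the space $C^\beta(M)$, $g^\lambda$ exists on $I$ and converges to $g$ in $C^1(I;C^\beta(M))$. Then \eqref{ode} shows that $g_t^\lambda\to g_t$ in $C^\beta(I\times M)$.

\emph{The phases.} The phase $\varphi_j$ is still characteristic, because $\Sigma(\xi,\xi)=0$. For $i\ne j$ we try
\[
\varphi_i^\app=\varphi_i+\sum_{k=1}^Q\big(\lambda^{-k}u_k(z)+\lambda^{-k-1}w_k(z,\lambda\varphi)\big)\qquad\text{on }\Omega_i .
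\]
The coefficient of $\lambda^{-k}$ in $(\partial_t\varphi_i^\app)^2-\sigma^\lambda(d\varphi_i^\app,d\varphi_i^\app)$ is
\[
2\,\partial_t\varphi_i\,\big(L_iu_k+(L_i\varphi)\,\partial_\theta w_k\big)+\text{terms already known}.
\]
Its mean determines $u_k$ by integration along the rays, with $u_k=0$ on the bottom of $\Omega_i$. Its oscillating part determines $w_k$, with mean zero, by \eqref{trans}. Inductively, $w_k$ is supported in the union of the $z$-supports of the $b_n$. Let $\varphi_i^\lambda$ solve the equation in (S1) for $\sigma^\lambda$, with the data of $\varphi_i^\app$ on the bottom of $\Omega_i$. By the Appendix it exists on $\Omega_i$ and differs from $\varphi_i^\app$ by $O_{C^m}(\lambda^{-m})$. This proves the assertions about the phases, as well as (S1) and (S2). All the equations were solved forward in time or by Lemma~\ref{LemControl}, so (S4) holds too.

\emph{Condition (S3).} Suppose that it fails for a phase $\varphi_i$ and one of its windows along a sequence $\lambda\to\infty$. After passing to a subsequence, the values of $s$ and the offending rays converge. The offending solutions $y^\lambda$, normalized to unit length, are uniformly Lipschitz and may be assumed to converge uniformly to some $y$. We have
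\[
e_i^\lambda=e_i+\xi_j(\eta_i)\,\partial_\theta W_1(z,\lambda\varphi)+o(1).
\]
The middle term is zero if $i=j$. If $i\ne j$, then along the ray
\[
(L_i^\lambda\varphi)\,\partial_\theta W_1=\frac d{dt}\big(\lambda^{-1}W_1(z,\lambda\varphi)\big)+O(\lambda^{-1}),
\]
and $L_i^\lambda\varphi\to L_i\varphi>0$ uniformly. So the middle term tends weakly to zero. Hence $e_i^\lambda\rightharpoonup e_i$ as functions of $t$. It follows that $\cD_iy=0$ and that $y\cdot e_i=0$ on the window, which contradicts (S3) for the given state.

\emph{The energy.} Consider
\[
f^\lambda=\tfrac12|X_t^\lambda|^2-\tfrac12\sigma^\lambda:(dX^\lambda\cdot dX^\lambda)-\tfrac p3X^\lambda\cdot N(X^\lambda).
\]
Up to an error that tends to zero in $C^1$, it is a polynomial in $\lambda^{-1}$ whose coefficients are smooth functions of $(z,\lambda\varphi)$. Since $d\varphi\ne0$, repeated integration by parts in $x$ shows that each coefficient may be replaced by its mean in $\int_Mf^\lambda$, with an error that tends to zero in $C^1(I)$. The mean of the leading coefficient is
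\[
f+\tfrac12\big(\varphi_t^2-\sigma(\xi,\xi)\big)\langle|\partial_\theta W_1|^2\rangle=f,
\]
where $f$ is the same expression for the given state. Hence $\int_Mf^\lambda\to\int_Mf$ in $C^1(I)$. Next, $\sigma^\lambda$, $g^\lambda$ and $g_t^\lambda$ converge uniformly, and $\sigma_t^\lambda-\sigma_t=\varphi_t\,\partial_\theta b_1(z,\lambda\varphi)\Sigma+O(\lambda^{-1})$ is bounded and oscillates in $x$ with mean zero. So $\int_M\sigma^\lambda:g^\lambda$ and the dissipation term of \eqref{energy} also converge in $C^1(I)$. Thus $\cE^\lambda\to\cE$ in $C^1(I)$.
\end{proof}

\subsection{Prescribing the profile}
Lemma~\ref{LemWave} only allows profiles for which $\cT W$ is parallel to $e$. The next lemma removes this restriction, up to a small error.

\begin{lem}\label{LemStep}
Let a state, a profile $W^*\in\cC_j$ supported in $K_j$, and $\eps>0$ be given. There are a state $(\hat X,\hat\sigma,\hat g,\hat\varphi_i)$ at distance less than $\eps$ and a number $\lambda$ such that
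\begin{equation}\label{step}
\big|\partial\hat X-\partial X-\partial_\theta W^*(z,\lambda\hat\varphi_j)\otimes\partial\varphi_j\big|<\eps\qquad\text{on }I\times M .
\end{equation}
\end{lem}
\begin{proof}
\emph{The auxiliary wave.} Let $\psi=\varphi_l$ be a sibling of $\varphi=\varphi_j$. Let $A$ be the $3\times3$ matrix solution of $\cT_lA=0$ with $A=\chi_0\,\mathrm{Id}$ at $t=a$. Here $\chi_0$ is supported in the interior of $B^0$ and equals one on $B(x_0,(1+3c_*)r)$. Then $A$ is invertible on $K_j$. Put
\[
\bc(\theta)=(\cos\theta,\sin\theta,\cos2\theta)^T,
\]
and let $\mathbf C$ be its antiderivative with mean zero. We have $\bc'+\bc'''=(0,0,6\sin2\theta)^T$ and $\bc''+\bc''''=(0,0,12\cos2\theta)^T$. Hence the first four derivatives of $\bc$ span $\R^3$ for every $\theta$.

Let $\chi(t)$ equal one between the windows, and zero before $J^-$ and after $J^+$. Then $\cT_l(\chi A\mathbf C)=\chi'A\mathbf C$ is supported in the two windows. Applying Lemma~\ref{LemControl} in each window, we find $P,q\in\cC_l$ such that $\cT_lP=qe_l$, $q$ is supported in the windows, and $P=A\mathbf C$ between them.

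Fix $\eps_1>0$ so small that $\eps_1|\partial_\theta P|\,|\partial\psi|<\eps/4$. Apply Lemma~\ref{LemWave} to $(\eps_1P,\eps_1q)$, with phase $\psi$, $m=10$ and a large frequency $\omega$. The new state is at distance less than $\eps/4$ from the old one, and $|\partial X^\omega-\partial X|<\eps/4$. We write $L^\omega$, $\cT^\omega$, $e^\omega$ for the objects that belong to its $j$-th phase.

\emph{Steering.} We say that a function on $K_j$ is $O_*(\omega^k)$ if its $z$-derivatives of order $n$ are $O(\omega^{k+n})$. This is needed only for $n\le3$, and for at most seven derivatives of $e^\omega$. Near $K_j$ we have $\sigma^\omega=\sigma$ and $\varphi^\omega-\varphi=O_{C^{10}}(\omega^{-1})$. So \eqref{expX} gives
\[
e^\omega=e+\eps_1\,d\psi(\eta)\,A\,\bc(\omega\psi)+O_*(\omega^{-1}),\qquad\cT^\omega=L^\omega+O_*(1).
\]
Therefore, for $n=1,\dots,4$,
\[
\omega^{-n}(\cT^\omega)^ne^\omega=\eps_1\,d\psi(\eta)\,(L\psi)^nA\,\bc^{(n)}(\omega\psi)+O_*(\omega^{-1}).
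\]
Let $B$ be the $3\times4$ matrix with these columns. By \eqref{trans} and the choice of $\bc$, the matrix $BB^T$ is invertible on $K_j$, uniformly for large $\omega$. Put $G=\cT^\omega W^*$, which is $O_*(1)$. Define scalars $G_n$ by $(\omega^nG_n)_{n=1}^4=B^T(BB^T)^{-1}G$. Then
\[
G=\sum_{n=1}^4G_n\,(\cT^\omega)^ne^\omega,\qquad G_n=O_*(\omega^{-n}).
\]
For a scalar $f$ we have $\cT^\omega(fY)=(L^\omega f)Y+f\cT^\omega Y$. Using this repeatedly gives $G=\cT^\omega\tilde W+be^\omega$, where
\[
\tilde W=\sum_{n=1}^4\sum_{k=0}^{n-1}\big((-L^\omega)^kG_n\big)(\cT^\omega)^{n-1-k}e^\omega,\qquad b=\sum_{n=1}^4(-L^\omega)^nG_n .
\]
Each term of $\tilde W$ is $O(\omega^{k-n}\omega^{n-1-k})=O(\omega^{-1})$. The same holds for $\partial_\theta\tilde W$, since $\theta$ enters only through $W^*$. These formulas are local in $z$ and linear in $W^*$. Hence $W=W^*-\tilde W$ and $b$ are supported in $K_j$ and belong to the space $\cC_j$ of the new state. They satisfy $\cT^\omega W=be^\omega$.

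Fix $\omega$ so large that $|\partial_\theta W\otimes\partial\varphi^\omega-\partial_\theta W^*\otimes\partial\varphi|<\eps/4$. Now apply Lemma~\ref{LemWave} to $(W,b)$, with phase $\varphi^\omega$ and a large frequency $\lambda$. Then \eqref{expX} gives \eqref{step}.
\end{proof}

\section{A Nash--Kuiper theorem for the surface Navier--Stokes equations}\label{s_NK}
We recall Kuiper's corrugation \cite{Kuiper,CDS}. Let $X$ be an immersion, with $h=dX\cdot dX$ and unit normal $\bn$. Let $\xi\ne0$ be a covector and $a\ge0$ an amplitude with $a|\xi|_h$ small. Put $\varrho=(1+a^2|\xi|_h^2)^{1/2}$ and define $\alpha\ge0$ by $J_0(\alpha)=1/\varrho$, where $J_0$ is the Bessel function. Then $\alpha=\sqrt2\,a|\xi|_h+\dots$ is a smooth function of $a|\xi|_h$. The vector
\begin{equation}\label{kuiper}
\partial_\theta W^*=\big(\varrho\cos(\alpha\cos\theta)-1\big)\frac{dX(h^{-1}\xi)}{|\xi|_h^2}+\varrho\sin(\alpha\cos\theta)\frac{\bn}{|\xi|_h}
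\end{equation}
has mean zero in $\theta$, so it defines a profile $W^*$ with mean zero. A direct computation gives $|\partial_\theta W^*|\le Ca$, with an absolute constant $C$, and
\begin{equation}\label{gain}
(dX+\partial_\theta W^*\otimes\xi)\cdot(dX+\partial_\theta W^*\otimes\xi)=h+a^2\xi\otimes\xi .
\end{equation}

\begin{thm}\label{ThmNK}
Let $(\bar X,\bar\sigma,\bar g)$ be a subsolution on $[0,T]$, with defect $\bar D$ and energy $\bar\cE$. Let $t_*\in(0,T)$, $\beta\in(0,1)$ and $\eps>0$. There are weak solutions $(X^s,\pi^s)$, $s\in[0,1]$, of \eqref{NS} on $[0,T]$ with the following properties.
\begin{enumerate}[(a)]
\item $X^s\in C^1([0,T]\times M)$, each $X^s(t)$ is an embedding, and $\sigma^s$ is positive definite.
\item $\|X^s-\bar X\|_{C^0}+\|(\sigma^s,g^s,g_t^s)-(\bar\sigma,\bar g,\bar g_t)\|_{C^\beta}+\|\cE^s-\bar\cE\|_{C^1}<\eps$.
\item $\|X^s-\bar X\|_{C^1}\le C\|\bar D\|_{C^0}^{1/2}$, where $C$ depends only on $M$ and on a bound for the $C^0$ norms of $\bar\sigma$, $\bar g$ and $(d\bar X\cdot d\bar X)^{-1}$.
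\item The solutions coincide for $t\le t_*$. At some later time $t_1$ there is a continuum of different surfaces among the $X^s(t_1,M)$.
\end{enumerate}
\end{thm}
\begin{proof}
All inequalities below are meant on $[0,T]\times M$. Take a state from Lemma~\ref{LemStart}, and denote its map by $X_0$, its defect by $D_0$ and its induced metric by $h_0$. We take it so close to the subsolution that $X_0(t)$ is an embedding, $D_0$ is positive definite and \eqref{cone} holds for $D_0$. Then there is $c_1>0$ with the following property. If the phases are changed by at most $c_1$ in $C^1$ and $|B-D_0|\le c_1$, then \eqref{cone} holds for $B$, and $B\le2D_0$.

Let $d_0=\sup h_0^{-1}:D_0$, and let $c_0$ be a small absolute constant. Put
\[
\vartheta=\min\{\tfrac12,c_0/d_0\},\qquad\delta_q=(1-\vartheta)^q .
\]
We construct states with maps $X_q$ and defects $D_q$ such that
\begin{equation}\label{ind}
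|D_q-\delta_qD_0|\le c_1\vartheta\delta_q .
\end{equation}
Each of them is obtained from the previous one by finitely many applications of Lemma~\ref{LemStep}. The tolerance in each application may be as small as we please, given all that has been constructed before. We take the tolerances summable, with a small sum. Then all phases stay within $c_1$ of the initial ones, and all stresses stay close to $\bar\sigma$.

\emph{One stage.} Assume \eqref{ind}, and put $B=D_q-\delta_{q+1}D_0$. Then $|B/(\vartheta\delta_q)-D_0|\le c_1$. So on each core $B=\sum\rho_j\xi_j\otimes\xi_j$, with smooth $\rho_j>0$. Take smooth functions, one supported in each core, whose squares add up to one on $[0,T]\times M$. Let $a_j$ be $\rho_j^{1/2}$ times the function belonging to the cone of $\varphi_j$. Then
\begin{equation}\label{dec}
B=\sum_ja_j^2\,\xi_j\otimes\xi_j,\qquad\sum_ja_j^2|\xi_j|_{h_0}^2\le2\vartheta\delta_qd_0\le2c_0 .
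\end{equation}
We treat the indices $j$ one after another. For each $j$, let $W^*$ be the profile \eqref{kuiper} formed with $a_j$ and with the current $X$ and $\xi_j$. It is defined on a slightly larger time interval than $[0,T]$, and we cut it off in $t$ outside $[0,T]$. Then we apply Lemma~\ref{LemStep}.

By \eqref{step} and \eqref{gain}, this increases the induced metric $h$ by $a_j^2\xi_j\otimes\xi_j$, up to an arbitrarily small error. In particular $h\ge h_0/2$ throughout, and $a_j|\xi_j|_h\le3c_0^{1/2}$, so that \eqref{kuiper} is defined. The metric $g$ and the phases change arbitrarily little. After the last index we thus have $D_{q+1}=D_q-B$ up to an arbitrarily small error, which gives \eqref{ind} for $q+1$.

Each step preserves embeddedness. Indeed, if $c_0$ is small, then $|d\hat X-dX|_h\le\frac12$. For points at a small $h$-distance $\ell$ we have $|X(x)-X(x')|\ge\frac34\ell$, and hence $|\hat X(x)-\hat X(x')|\ge\frac14\ell$. The remaining pairs of points stay apart if $\|\hat X-X\|_{C^0}$ is small.

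\emph{Convergence.} Let $C$ denote constants of the kind allowed in (c). We have $|\partial\varphi_j|\le C|\xi_j|_{h_0}$ by (S1), and the cores have bounded multiplicity. So \eqref{step} and \eqref{dec} give
\[
\|X_{q+1}-X_q\|_{C^1}\le C(\delta_qd_0)^{1/2}.
\]
Since $d_0\le C\|\bar D\|_{C^0}\le C$, we have $\vartheta\ge1/C$. Hence $X_q$ converges in $C^1$ to a map $X$ that satisfies (c). The stresses, the metrics and the time derivatives of the metrics converge in $C^\beta$, and the energies converge in $C^1$. The limit satisfies \eqref{mom} in the sense of distributions and \eqref{con} pointwise. By \eqref{ind} it satisfies \eqref{iso}. So it is a weak solution, its energy \eqref{energy} is the limit of the energies, and (b) holds.

By \eqref{iso}, $X(t)$ is an immersion. We choose the tolerances after stage $q$ so small that their sum is less than
\[
\tfrac14\min\big\{|X_q(t,x)-X_q(t,x')|:\ \operatorname{dist}(x,x')\ge1/q\big\}.
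\]
Then $X(t)$ is injective, which proves (a).

By (S4), the solutions coincide for $t\le t_*$. The convergence is uniform in $s$, so
\[
s\mapsto\int_M|X^s(t_1)|^2dA=\int_{X^s(t_1,M)}|y|^2\,d\mathcal H^2(y)
\]
is continuous. By Lemma~\ref{LemStart} it is not constant if the tolerances are small. It therefore takes a continuum of values, and its value depends only on the surface. This proves (d).
\end{proof}

\section{Non-uniqueness of Leray--Hopf solutions}\label{s_non}
If $\bar\cE'<0$ on $[0,T]$ and $\eps$ is small, the solutions in Theorem~\ref{ThmNK} have strictly decreasing energy. They are then Leray--Hopf solutions, and they satisfy the energy inequality between any two times. It remains to find such subsolutions.

\begin{lem}\label{LemSub}
Let $(\bar X,\bar\pi)$ be a smooth solution on $[0,T]$, consisting of embeddings, with positive definite stress $\bar\sigma$. Then $(\bar X,\bar\sigma,\bar g)$ is a $C^\infty$ limit of subsolutions on $[0,T]$ with $\cE'<0$.
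\end{lem}
\begin{proof}
Let $Y=\cR(-1)=\Div(\Psi\bar\gamma\nabla\bar X)$, as in Lemma~\ref{LemDiv}. The tensor $k=2\,d\bar X\cdot dY+\bar g$ satisfies $\bar\gamma:k=0$. Let $\rho=e^{-\Lambda t}$ with $\Lambda\ge1$, and put
\[
g^\delta=\bar g\exp(\delta\rho\,\bar\gamma k),\qquad\pi^\delta=\bar\pi-\delta\rho''\Psi .
\]
Then $\det g^\delta=1$. Define $\sigma^\delta$ by \eqref{con}. For small $\delta$, let $X^\delta$ solve \eqref{mom} with the Cauchy data of $\bar X+\delta\rho Y$ at $t=T$.

Below, $\partial_\delta$ is taken at $\delta=0$, and the $O$-terms refer to any norm $C^n(M)$, with constants independent of $\Lambda$ and $t$. We have $\partial_\delta\sigma=\rho''\Psi\bar\gamma+O(\Lambda\rho)$. Hence $\cL\,\partial_\delta X=\rho''Y+O(\Lambda\rho)$. So $R=\partial_\delta X-\rho Y$ satisfies $\cL R=O(\Lambda\rho)$ and has zero data at $T$. The backward energy estimate gives $R_t=O(\rho)$, and integration in time gives $R=O(\rho/\Lambda)$. It follows that
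\[
\partial_\delta D=\rho\bar g-2\,d\bar X\cdot dR=\rho\big(\bar g+O(\Lambda^{-1})\big),\qquad\partial_\delta D_t=\rho\big(-\Lambda\bar g+O(1)\big).
\]
At $\delta=0$ we have $D=0$. So \eqref{dE} gives $\partial_\delta\cE'=\rho\big(-\Lambda\int_M\bar\sigma:\bar g+O(1)\big)$. Fix $\Lambda$ large. Then $D>0$ and $\cE'<0$ on $[0,T]$ for all small $\delta>0$.
\end{proof}

\begin{thm}\label{ThmMain}
Let $\mu>0$ and $p\in\R$. Let $(\bar X,\bar\pi)$ be a smooth solution of \eqref{NS} on $[0,T]$, consisting of embeddings, with positive definite stress $\bar\sigma$. For all $\eps>0$, $\beta\in(0,1)$ and $t_*\in(0,T)$ there are Leray--Hopf solutions $(X^s,\pi^s)$ on $[0,T]$ with the same initial data and strictly decreasing energy, which have properties (a) and (d) of Theorem~\ref{ThmNK} and satisfy
\[
\|X^s-\bar X\|_{C^1}+\|(\sigma^s,g^s,g^s_t)-(\bar\sigma,\bar g,\bar g_t)\|_{C^\beta}<\eps .
\]
\end{thm}
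\begin{proof}
Apply Theorem~\ref{ThmNK} to the subsolutions of Lemma~\ref{LemSub}. Their defect tends to zero, while the constant in (c) stays bounded.
\end{proof}

The next result needs neither a smooth solution nor a sign condition.

\begin{thm}\label{ThmData}
Let $\mu>0$, $p\in\R$ and $\beta\in(0,1)$. Let $X_0:M\to\R^3$ be a smooth embedding with area form $dA$, and let $v_0$ be a smooth velocity with zero surface divergence. Every neighborhood of $(X_0,v_0)$ in $C^1(M)\times C^0(M)$ contains initial data that have a continuum of Leray--Hopf solutions on some interval $[0,T]$. These solutions have strictly decreasing energy, $\pi$ and $g_t$ of class $C^\beta$, and properties (a) and (d) of Theorem~\ref{ThmNK}.
\end{thm}
\begin{proof}
Put $g_0=dX_0\cdot dX_0$ and $g_1=2\,dX_0\cdot dv_0$, so that $g_0^{-1}:g_1=0$. Let $g=g_0\exp(tg_0^{-1}g_1)$. Take for $\pi$ a negative constant such that the stress \eqref{con} is positive definite for $0\le t\le1$. For $0<\delta\ll\eps\ll1$, solve \eqref{mom} with the data $\big((1-\delta)X_0,\,v_0+\eps X_0\big)$. At $t=0$,
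\[
D=(2\delta-\delta^2)g_0,\qquad D_t=\delta g_1-2\eps(1-\delta)g_0 .
\]
By \eqref{dE}, $\cE'(0)=-2\eps\int_M\sigma:g_0+O(\delta)<0$. On a short interval we thus have a subsolution with $\cE'<0$ and $D=O(\delta)$. Theorem~\ref{ThmNK} gives solutions whose common initial data lie within $O(\eps+\delta^{1/2})$ of $(X_0,v_0)$.
\end{proof}

\begin{rem}
Let $M$ be the unit sphere and $g$ the round metric. For $p>0$, the sphere at rest with $\sigma=\frac p2\gamma$ satisfies the assumptions of Theorem~\ref{ThmMain} for every $T$. For $p=0$ and any $T$, take $0<\omega<1/T$, $X=\frac12\sin(\omega t+\frac12)\,x$ and $\sigma=\frac12\omega^2\gamma$. This is a subsolution, and $\cE'<0$ by \eqref{dE}. So unforced non-uniqueness also occurs on arbitrarily long time intervals.
\end{rem}

\begin{rem}\label{RemSharp}
Some roughness is unavoidable in these results. By Theorem~\ref{ThmWS}, the initial data cannot be those of a smooth solution on $[0,T]$ with positive definite stress. The velocity $X_t$ does not belong to $L^2(0,T;H^1(M))$, since it would otherwise be an admissible test function and $\cE$ would be constant. Finally, the stress cannot be of class $C^1$. If it were, the energy identity for the linear wave equation with source $pN(X)$ \cite[Ch.~3, \S8]{LM} would again make $\cE$ constant. Thus the range $\beta<1$ is the natural one.
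\end{rem}

\section{Conclusions and outlook}
On a given surface, the energy inequality leads to a well-posed problem for a viscous incompressible fluid. We have shown that this fails when the surface is free to move, even under positive tension and without external forces. The reason is that the surface viscosity does not act on bending motions, so that these can carry energy to arbitrarily small scales. Data with a continuum of Leray--Hopf solutions accumulate at all smooth data, although smooth solutions with positive definite stress are unique and stable in the same class.

Several questions remain. Our solutions live on finite time intervals, and we have not proved that Leray--Hopf solutions exist for arbitrary given data. The construction gives no H\"older exponent for the velocity, so the analogue of Onsager's threshold for \eqref{NS} is unknown. We also do not know whether uniqueness can fail for smooth data with compressive stress. Bending forces penalize the corrugations used here, and our results say nothing about models that include them. The behavior of those models as the bending stiffness tends to zero is a natural next problem.

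\section{Appendix}
We prove the two remainder estimates used in Lemma~\ref{LemWave}. Constants may depend on $Q$ and on the order of differentiation, but not on $\lambda$. The construction gives, for $n\ge1$,
\begin{equation}\label{sym}
|\partial^n\sigma^\lambda|+|\partial^nX^\app|+|\partial^n\partial\varphi_i^\app|\le C\lambda^{n-1}.
\end{equation}
The derivatives of order $n$ of the residuals are $O(\lambda^{n-Q})$ for the momentum equation and $O(\lambda^{n-Q-1})$ for the equation of the phase. In both cases we shall find a norm $\nu(t)$ of the error that vanishes initially and, as long as $\nu\le\lambda^{-1}$, satisfies
\begin{equation}\label{gron}
\nu(t)\le C\int^t\big(\nu+\lambda\nu^2+\lambda^{-Q}\big)\,dt'.
\end{equation}
For $Q\ge2$ and large $\lambda$, a continuity argument then gives $\nu\le C\lambda^{-Q}$. We fix an integer $n_0\ge m+3$.

\medskip\noindent{\bf The momentum equation.} The error $R=X^\lambda-X^\app$ has zero Cauchy data and solves
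\begin{multline*}
R_{tt}-\Div(\sigma^\lambda\nabla R)\\
=p\big(\partial_1R\times\partial_2X^\app+\partial_1X^\app\times\partial_2R+N(R)\big)-\text{residual}.
\end{multline*}
Let $\nu=\sum_{|\alpha|\le n_0}\lambda^{-|\alpha|}\|\partial_x^\alpha(R,\partial R)\|_{L^2(M)}$, where $\partial_x^\alpha$ stands for products of vector fields from a fixed spanning family on $M$. Apply $\lambda^{-|\alpha|}\partial_x^\alpha$ to the equation and use the basic energy estimate. Its constant is uniform because $\sigma^\lambda_t$ is bounded. The commutator with $\Div(\sigma^\lambda\nabla\,\cdot\,)$ consists of terms
\[
\lambda^{-|\alpha|}\,\partial_x^{\alpha'}\sigma^\lambda\;\partial_x^{\alpha''}dR,\qquad|\alpha''|\le|\alpha|,\quad|\alpha'|+|\alpha''|\le|\alpha|+1 .
\]
By \eqref{sym} they are at most $C\nu$ in $L^2$, and so are the terms linear in $R$ on the right-hand side. In two dimensions $\|dR\|_{L^\infty}\le C\lambda\nu$, so the product estimate bounds the contribution of $N(R)$ by $C\lambda\nu^2$. This is \eqref{gron}. In particular $\partial R$ stays bounded, and the solution extends smoothly to all of $I$.

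\medskip\noindent{\bf The phases.} Write $h(z,\xi)=\sigma^\lambda(\xi,\xi)^{1/2}$ and $q=d(\varphi_i^\lambda-\varphi_i^\app)$. Then $q$ vanishes on the bottom of $\Omega_i$. Differentiating the equation $\partial_t\varphi_i^\lambda=h(z,d\varphi_i^\lambda)$ in $x$ gives
\[
q_t-h_\xi(z,d\varphi_i^\app+q)\cdot\nabla q=\mathcal B(z,q)\,q+O(\lambda^{-Q}).
\]
The matrix $\mathcal B$ is built from first derivatives of $\sigma^\lambda$ and second derivatives of $\varphi_i^\app$. By \eqref{sym} it is bounded for small $q$, together with all its derivatives with respect to $\lambda^{-1}\partial_x$ and $\partial_q$. Let $\nu=\sum_{|\alpha|\le n_0}\lambda^{-|\alpha|}\sup|\partial_x^\alpha q|$, with the supremum over the time slice of $\Omega_i$.

Apply $\lambda^{-|\alpha|}\partial_x^\alpha$ and integrate along the backward characteristics, which stay in $\Omega_i$. A derivative of order $1\le n\le n_0$ of the transport coefficient is at most $C(\lambda^{n-1}+\lambda^n\nu)$. Hence the commutators are at most $C(\nu+\lambda\nu^2)$, and \eqref{gron} follows. Thus $d\varphi_i^\lambda$ stays away from zero and the second derivatives of $\varphi_i^\lambda$ stay bounded. So the characteristics do not cross, and the solution extends smoothly to all of $\Omega_i$. The difference $\varphi_i^\lambda-\varphi_i^\app$ itself is bounded by integrating its equation in $t$.

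\medskip
In both cases the Sobolev inequality and the equation turn the bound $\nu\le C\lambda^{-Q}$ into a bound $C\lambda^{m'-Q}$ for the error in $C^m$ of space-time, where $m'$ depends only on $m$. Taking $Q\ge m+m'$ gives the estimates used in Lemma~\ref{LemWave}. \qed

\end{document}
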